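\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{float}
\usepackage{thm-restate}
\usepackage{geometry}

\floatstyle{ruled}
\newfloat{algorithm}{htbp}{loa}
\floatname{algorithm}{Algorithm}

\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert_1}
\DeclareMathOperator{\pref}{pref}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}

\title{A tight bound for approximate agreement\\ with single-writer registers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In approximate agreement, $n$ asynchronous processes have to decide on values
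that lie in the convex hull of their inputs and within distance~$\eps$ of each
other. We study deterministic wait-free algorithms that communicate through
single-writer registers of unbounded size. For inputs in $[0,1]$, the number of
steps per process has been known since the 1990s to lie between
$\Omega(n+\log(1/\eps))$ and $\mathcal O(n\log(1/\eps))$. We show that neither
bound is tight, and that the step complexity is
\[
  \Theta\Big(n+\frac{n\log(1/\eps)}{\log n}\Big)
\]
for all $n\ge2$ and all $0<\eps<1$.

First, we give an algorithm that reduces the spread of the values by a factor
polynomial in $n$ using only $\mathcal O(n)$ steps. It works in every normed
space and needs no bound on the inputs. Second, we prove a matching lower bound,
which holds already for binary inputs. Lastly, we extend the lower bound to
registers with up to $d$ writers each, losing a factor of~$d$.
\end{abstract}

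\section{Introduction}

Asynchronous processes that may crash cannot reach consensus deterministically
by reading and writing shared memory~\cite{FLP,LA}. Approximate agreement,
introduced by Dolev et al.~\cite{DLPSW}, is the classical relaxation that avoids
this obstacle. Every process starts with an input and has to decide on a value
in the convex hull of the inputs of the participating processes
(\emph{validity}). Any two decisions may differ by at most a given $\eps>0$
(\emph{agreement}). The problem is solvable for every $\eps$, and the basic
quantitative question is how the cost grows with the required precision.

We study this question in the \emph{single-writer} model. There are $n\ge2$
deterministic processes, which communicate through atomic registers of unbounded
size. Each register can be read by everybody, but written only by its owner. A
\emph{step} is one read or one write, and an adversary chooses the order in
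which the processes take steps. Algorithms must be \emph{wait-free}: a process
has to decide after finitely many of its own steps, no matter what the others
do. The \emph{step complexity} of an algorithm is the largest number of steps
that one process takes in any execution. We write $T(n,\eps)$ for the optimal
step complexity for inputs in $[0,1]$, where $0<\eps<1$.

It is easy to see that $T(n,\eps)\ge n-1$. A process with input $0$ that runs
alone must decide~$0$. If it did so without reading any register of some other
process, then that process could already have run alone with input $1$ and
decided~$1$. The precision has a price as well. Herlihy~\cite{Herlihy} showed
that two processes with inputs $0$ and $1$ can be forced to take
$\Omega(\log(1/\eps))$ steps (see also~\cite{AspnesNotes}).

On the algorithmic side, the standard approach is to work in rounds. In each
round, a process reads all registers a constant number of times, and the spread
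of the values shrinks by a constant factor. The algorithm of Moran~\cite{Moran}
takes $\mathcal O(n\log(S/\eps))$ steps for real inputs of spread~$S$. To our
knowledge, these have remained the best bounds in the single-writer model: the
lower bound is the \emph{sum} of $n$ and $\log(1/\eps)$, and the upper bound is
their \emph{product}. With multi-writer registers, in contrast,
Schenk~\cite{Schenk} achieved the optimal step complexity $\Theta(\log(1/\eps))$
for inputs in $[0,1]$.

\subsection*{Our Results}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{l|c|c|c}
precision & previous lower bound & previous upper bound & this paper\\ \hline
$\eps=n^{-\Theta(1)}$ & $\Omega(n)$ & $\mathcal O(n\log n)$ & $\Theta(n)$\\
$\eps=2^{-n}$ & $\Omega(n)$ & $\mathcal O(n^2)$ & $\Theta(n^2/\log n)$\\
$\eps=2^{-L}$, $L\ge1$ & $\Omega(n+L)$ & $\mathcal O(nL)$ & $\Theta(n+nL/\log n)$
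\end{tabular}
\caption{Step complexity of wait-free approximate agreement on $[0,1]$ with
single-writer registers.\label{tab:bounds}}
\end{table}

We determine $T(n,\eps)$ up to an absolute constant factor over the whole range
of both parameters (cf.~Table~\ref{tab:bounds}). A budget of $\Theta(n)$ steps
per process turns out to buy $\Theta(\log n)$ bits of precision.

For the upper bound, we show that in $\mathcal O(n)$ steps every process can
compute a probability distribution on the participants, such that any two of
these distributions have $\ell_1$-distance at most $n^{-1/10}$. Averaging the
current values with these weights reduces their spread by a factor of
$n^{1/10}$, in any dimension and for any norm.

For the lower bound, we let the adversary repeatedly activate a process whose
registers a fixed victim is not about to read. This costs the victim, or the
average process, $\Omega(n)$ steps, while the disagreement shrinks by a factor
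of at most~$n^4$. The same argument applies when every register has a limited
number of writers.

\subsection*{Further Related Work}

Attiya, Lynch and Shavit~\cite{ALS} studied the \emph{time} complexity of
wait-free approximate agreement with single-writer registers, measured in
executions where no process fails and all run at about the same speed. They
proved that it is $\Theta(\log n)$. This does not bound the number of steps
under an arbitrary schedule. Their algorithm weighs inputs by means of counters
that record the progress of processes, an idea that we also use.

For \emph{multi-writer} registers, Attiya and Ellen~\cite{AE} gave an algorithm
with step complexity $\mathcal O(\log n\,(\log n+\log(S/\eps)))$ that also
handles multidimensional inputs. They further showed that the step complexity
cannot be bounded in terms of $S/\eps$ alone.

Tight bounds are known for the number of \emph{rounds} in several models. In the
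iterated immediate snapshot model, $\lceil\log_2(1/\eps)\rceil$ rounds are
necessary and sufficient for $n\ge3$ processes~\cite{HS,FPR}. In particular, our
upper bound cannot be obtained by simulating that model round by round, even at
a cost of $\Theta(n)$ steps per round. Faster convergence per round is possible
when only few processes may fail, see Fekete~\cite{Fekete} and Biran, Moran and
Zaks~\cite{BMZ}. Approximate agreement has also been studied on
graphs~\cite{AER}.

Our lower bound is phrased in terms of the preferences used by
Herlihy~\cite{Herlihy}, and it relies on a chain of indistinguishable
configurations, as do many lower bounds for approximate
agreement~\cite{Fekete}. Our algorithm uses a doorway in the spirit of
Lamport~\cite{Lamport}, and it lets processes watch each other along an
expander. Expanders were used to spread information through single-writer
registers by Chlebus, Kowalski and Shvartsman~\cite{CKS}.

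\section{Results}

We begin with the upper bound. The \emph{spread} of an execution is the diameter
of the set of inputs of the processes that take at least one step. We write
$\log^+t=\max\{0,\log t\}$, with $\log^+0=0$. All constants hidden in the
asymptotic notation are absolute.

\begin{restatable}{theorem}{thmUpper}\label{thm:upper}
For every $n\ge2$, every $\eps>0$ and every normed real vector space, there is a
deterministic wait-free algorithm for $\eps$-approximate agreement with
single-writer registers in which every process takes
\[
  \mathcal O\Big(n+\frac{n\log^+(S/\eps)}{\log n}\Big)
\]
steps in every execution of spread $S$. The algorithm does not need to know~$S$.
\end{restatable}

Our second result says that this is optimal, even if there are only two possible
inputs and both are known in advance.

\begin{restatable}{theorem}{thmLower}\label{thm:lower}
Let $n\ge2$ and $0<\eps<1$. Every deterministic wait-free algorithm for
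$\eps$-approximate agreement with single-writer registers and inputs in
$\{0,1\}$ has step complexity
\[
  \Omega\Big(n+\frac{n\log(1/\eps)}{\log n}\Big).
\]
\end{restatable}

Together, the two theorems determine the step complexity of the problem.

\begin{corollary}
For all $n\ge2$ and $0<\eps<1$ we have
$T(n,\eps)=\Theta(n+n\log(1/\eps)/\log n)$.
\end{corollary}

In particular, linear step complexity is possible exactly when $1/\eps$ is
bounded by a polynomial in~$n$. Comparing with Schenk's bound, we also see that
for every $\eps\le1/n$, single-writer registers are slower than multi-writer
registers by a factor of $\Theta(n/\log n)$.

One may ask how many writers per register are needed to remove this slowdown.
We say that an algorithm uses \emph{$d$-writer registers} if each register has a
fixed set of at most $d$ processes that may write to it.

\begin{restatable}{theorem}{thmWriters}\label{thm:writers}
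Let $d\ge1$, $n\ge6d$ and $0<\eps<1$. Every deterministic wait-free algorithm
for $\eps$-approximate agreement with $d$-writer registers and inputs in
$\{0,1\}$ has step complexity at least
\[
  \frac{n}{192\,d}\Big(1+\frac{\log(1/\eps)}{\log n}\Big).
\]
\end{restatable}

Hence a step complexity of $\mathcal O(\log(1/\eps))$ requires a register with
$\Omega(n/\log n)$ writers.

\section{Schedules and preferences}\label{sec:pref}

The processes are numbered $1,\dots,n$. A \emph{configuration} consists of the
states of all processes and the contents of all registers. Initially, the input
of a process is part of its own state only. Local computation is free. A
\emph{schedule} $\sigma$ is a finite sequence of processes, and $C\sigma$ is the
configuration obtained from $C$ by letting the processes take steps in this
order. We write $p^j$ for the schedule consisting of $j$ copies of~$p$. For
convenience, a process that has decided may still be scheduled. Such an
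\emph{idle} step changes nothing and is not counted in the step complexity.

Fix a wait-free algorithm for $\eps$-approximate agreement on the real line. All
configurations below are reachable from an initial one. The \emph{preference}
$\pref_p(C)$ of process $p$ is the value on which $p$ decides if it runs alone
from~$C$. The \emph{gap} of $C$ is
\[
  \gap(C):=\max_{p,q}\,|\pref_p(C)-\pref_q(C)|.
\]
We will use three facts.
\begin{enumerate}[(P1)]
\item A process does not change its own preference: $\pref_p(Cp)=\pref_p(C)$.
\item If $C$ and $C'$ agree on the state of $p$ and on all registers, then
$\pref_p(C)=\pref_p(C')$.
\item If $\gap(C)>2\eps$, then no process has decided in $C$.
\end{enumerate}
The first two are immediate. For the third, note that once a process has decided
on a value, agreement forces all preferences to be within $\eps$ of that value.

Call two configurations \emph{linked} if some process has the same preference in
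both. If $C_0,\dots,C_k$ is a sequence in which consecutive configurations are
linked, then the triangle inequality gives
\begin{equation}\label{eq:chain}
  |\pref_p(C_0)-\pref_q(C_k)|\le\sum_{i=0}^k\gap(C_i)
  \qquad\text{for all processes $p,q$.}
\end{equation}

\section{Lower bound construction}\label{sec:lower}

Both lower bounds rest on the following lemma.

\begin{lemma}\label{lem:lower}
Let $n\ge6d$ and $m=\lfloor n/(6d)\rfloor$, and let $k\ge0$ be an integer with
$n^{-4k}>2\eps$. Then every deterministic wait-free algorithm for
$\eps$-approximate agreement with $d$-writer registers and inputs in $\{0,1\}$
has an execution in which some process takes at least $km/2$ steps.
\end{lemma}

\begin{proof}
Fix a process $x$ and put $N:=nm$. Since $n\ge6d\ge6$, we have
\begin{equation}\label{eq:params}
  (2m+1)d\le\frac n3+\frac n6\le n-3
  \qquad\text{and}\qquad
  8N(N+3)\le 8\cdot\frac{n^2}6\cdot\frac{n^2}4\le n^4 .
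\end{equation}
Call a schedule \emph{expensive} if it contains $x$ at least $m$ times or has
length at least~$N$. We will show that for every configuration $C$ there is an
expensive schedule $\sigma$ with
\begin{equation}\label{eq:round}
  \gap(C\sigma)\ge\gap(C)/n^4 .
\end{equation}
Write $g:=\gap(C)$. We may assume that $g>0$. The first claim finds a single
write with a noticeable effect on the preference of~$x$.

\begin{claim}\label{cl:write}
There is a process $y\ne x$ for which one of the following holds.
\begin{enumerate}[(i)]
\item $\gap(Cy^N)\ge g/4$.
\item For some $0\le i<N$, the next step of $y$ in $D:=Cy^i$ is a write, and
\[ |\pref_x(D)-\pref_x(Dy)|\ge g/(4N). \]
\end{enumerate}
\end{claim}

\begin{proof}
Choose $y$ with $|\pref_x(C)-\pref_y(C)|\ge g/2$. By (P1) we have
$\pref_y(Cy^N)=\pref_y(C)$. So if (i) fails, then
$|\pref_x(C)-\pref_x(Cy^N)|\ge g/4$, and one of the $N$ steps of $y$ changes the
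preference of $x$ by at least $g/(4N)$. By (P2), this step is a write.
\end{proof}

In case (i), the schedule $y^N$ satisfies~\eqref{eq:round}. In case (ii), we
bring in a third process whose steps $x$ will not notice for a while.

\begin{claim}\label{cl:hidden}
In case (ii), there is an expensive schedule $\tau$ with
$\gap(D\tau)\ge g/(8N(N+3))$.
\end{claim}

\begin{proof}
Let $\mathcal R$ consist of the register that $y$ is about to write in $D$, the
registers that $x$ accesses in $m$ solo steps from $D$, and the registers that
$x$ accesses in $m$ solo steps from~$Dy$. Then $|\mathcal R|\le2m+1$.
By~\eqref{eq:params}, there is a process $z\notin\{x,y\}$ that is not allowed to
write any register in~$\mathcal R$. By the triangle inequality, we can choose
the schedule $e$ to be either empty or equal to $y$ such that
\begin{equation}\label{eq:far}
  |\pref_x(De)-\pref_z(D)|\ge g/(8N).
\end{equation}
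Define
\[
  E_j:=Dz^je\,x^m\quad(0\le j\le N)
  \qquad\text{and}\qquad F:=Dz^N .
\]
The steps of $z$ do not change any register in $\mathcal R$. Therefore the final
part $e\,x^m$ performs the same reads and writes, with the same values, for
every $j$, and it accesses only registers in~$\mathcal R$.

We show that consecutive configurations in the sequence
\[
  E_0,\;E_1,\;\dots,\;E_N,\;Fe,\;F
\]
are linked. Let $0\le j<N$ and consider the next step of $z$ in $Dz^j$. If it is
a read or an idle step, then $E_j$ and $E_{j+1}$ differ at most in the state
of~$z$, so $x$ has the same preference in both by (P2). If it is a write, then
it goes to a register outside $\mathcal R$ and commutes with $e\,x^m$. Hence
$E_{j+1}=E_jz$, and $z$ has the same preference in both by (P1). Finally, (P1)
shows that $x$ has the same preference in $E_N=Fe\,x^m$ and in $Fe$, and that
$y$ has the same preference in $Fe$ and in~$F$.

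Again by (P1), we have $\pref_x(E_0)=\pref_x(De)$ and $\pref_z(F)=\pref_z(D)$.
So \eqref{eq:chain} and~\eqref{eq:far} imply that one of these $N+3$
configurations has gap at least $g/(8N(N+3))$. Each of them is reached from $D$
by a schedule that contains $x^m$ or $z^N$, and such a schedule is expensive.
\end{proof}

By~\eqref{eq:params}, the expensive schedule $y^i\tau$
satisfies~\eqref{eq:round}. This establishes~\eqref{eq:round} in both cases.

Now consider the initial configuration in which $x$ has input $0$ and all other
processes have input~$1$. By validity, every process prefers its own input, so
the gap is~$1$. Applying~\eqref{eq:round} $k$ times, we obtain a concatenation
of $k$ expensive schedules that leads to a configuration with gap at least
$n^{-4k}>2\eps$. By (P3), no process has decided, so none of the steps was idle.
If at least $k/2$ of these schedules contain $x$ at least $m$ times, then $x$
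has taken at least $km/2$ steps. Otherwise there are at least $kN/2$ steps in
total, and some process has taken at least $kN/(2n)=km/2$ of them.
\end{proof}

\section{Upper bound construction}\label{sec:upper}

Our algorithm repeats a procedure in which the processes approximately agree on
weights for their inputs. A \emph{probability vector} is a vector in
$[0,1]^n$ whose entries sum to~$1$.

\begin{lemma}\label{lem:upper}
For every $n\ge2$ there is a deterministic procedure with single-writer
registers in which every process $p$ submits an input and, after
$\mathcal O(n)$ of its own steps, returns a probability vector~$\pi_p$. Whenever
two (not necessarily distinct) processes $p$ and $q$ return,
\begin{enumerate}[(a)]
\item $\norm{\pi_p-\pi_q}\le n^{-1/10}$, and
\item $p$ has read the input of every process $z$ with $\pi_q(z)>0$.
\end{enumerate}
\end{lemma}

The idea is as follows. Every process raises a counter, which we call its
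height. It then reads all heights and publishes each reading before it takes the
next one. Everybody uses the smallest published reading of each height. A
process that stalls can thus withhold only one reading, which does little harm
as long as there are few readers. If there are many readers, then almost all
processes notice one of them and stop raising their heights, and it hardly
matters when a height was read. In both cases the processes obtain nearly the
same vector of heights.

If this vector is large, then it can simply be normalized. If it is small, then
few processes have reached full height. There is then enough time to read each
of them many times, which yields a second, more accurate estimate. The procedure
interpolates between the two.

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
We first fix who watches whom. The following is the standard expansion property
of the incidence graph of points and lines in a finite plane.

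\begin{claim}\label{cl:expander}
There are sets $\Gamma(1),\dots,\Gamma(n)$ of at most $2\sqrt n$ processes each
such that, for every set $R$ of at least $n^{3/4}$ processes, at most $8n^{3/4}$
processes $z$ satisfy $\Gamma(z)\cap R=\emptyset$.
\end{claim}

\begin{proof}
Let $Q$ be a power of two with $\sqrt n\le Q<2\sqrt n$. Assign to the processes
distinct points of $\mathbb F_Q^2$, and also distinct non-vertical lines. This
is possible because there are $Q^2\ge n$ of each. Let $\Gamma(z)$ consist of the
processes whose point lies on the line of~$z$, so that $|\Gamma(z)|\le Q$.

A uniformly random non-vertical line contains a given point with probability
$1/Q$, and two given distinct points with probability at most $1/Q^2$. Hence the
number of points of $R$ on this line has mean $|R|/Q$ and variance at most
$|R|/Q$. By Chebyshev's inequality, it is zero with probability at most $Q/|R|$.
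So at most $Q^3/|R|\le8n^{3/4}$ non-vertical lines avoid the points of~$R$.
\end{proof}

We use the parameters
\[
  s:=\lceil n^{1/4}\rceil,\qquad
  \theta:=132\,n^{17/20},\qquad
  r:=\lceil 24\,n^{1/10}\ln n\rceil .
\]
Each process owns one register with the following fields:
\begin{itemize}
\item \textsf{input} and $\mathsf{seen}[1],\dots,\mathsf{seen}[n]$, initially
empty;
\item \textsf{height} and $\mathsf{miss}[1],\dots,\mathsf{miss}[n]$,
initially~$0$;
\item two flags \textsf{marked} and \textsf{closed}, initially unset.
\end{itemize}
A read returns the whole register. The owner changes a field by rewriting the
register, keeping the other fields as they are. A \emph{collect} consists of
reading all $n$ registers, one after the other. The procedure is given in
Algorithm~\ref{alg:weights}.

\begin{algorithm}[H]
\caption{The procedure for process $p$.\label{alg:weights}}
\begin{enumerate}[1.]
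\item Write the submitted value to \textsf{input}.
\item For $i=1,\dots,s$: read the registers of all processes in $\Gamma(p)$. If
one of them has \textsf{closed} set, go to line~4. Otherwise write
$\mathsf{height}:=i$.
\item Collect. If no register read has \textsf{closed} set, then set
\textsf{marked}.
\item Set \textsf{closed}.
\item For $z=1,\dots,n$: read the height of $z$, and then write it to
$\mathsf{seen}[z]$.
\item Collect. For every $z$, let $a_p(z)$ be $1/s$ times the smallest non-empty
entry $\mathsf{seen}[z]$ in this collect. If $\norm{a_p}\ge\theta$, return
$\pi_p:=a_p/\norm{a_p}$.
\item For every $z$ with $a_p(z)=1$, repeat $r$ times: read the register of $z$,
and if it does not have \textsf{marked} set, write
$\mathsf{miss}[z]:=\mathsf{miss}[z]+1$.
\item Collect. For every $z$ with $a_p(z)=1$, let $b_p(z):=1-M/r$, where $M$ is
the largest entry $\mathsf{miss}[z]$ in this collect. For all other $z$, let
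$b_p(z):=0$.
\item Let $v_p(z):=n^{b_p(z)}-1$ for every $z$, and return
\[
  \pi_p:=\frac{a_p}{\theta}
  +\Big(1-\frac{\norm{a_p}}{\theta}\Big)\frac{v_p}{\norm{v_p}} .
\]
\end{enumerate}
\end{algorithm}

The minimum in line~6 exists because the collect includes the register of $p$
itself. We will see in Claim~\ref{cl:marks} that $v_p\ne0$, so $\pi_p$ is a
probability vector in both cases. Line~2 takes $\mathcal O(s\sqrt n)$ steps.
Line~7 is reached only if $\norm{a_p}<\theta$, so it takes at most
$2\theta r=\mathcal O(n^{19/20}\log n)$ steps. Every other line takes at most
$2n$ steps. The total is $\mathcal O(n)$.

For the rest of the proof, fix a finite execution. We say that a process
\emph{closes} when it executes line~4. We first show that the vectors $a_p$ are
close to each other.

\begin{claim}\label{cl:heights}
If $p$ and $q$ return, then $\norm{a_p-a_q}\le22\,n^{3/4}$.
\end{claim}

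\begin{proof}
For every $z$, consider the earliest read of the height of $z$ that any process
performs in line~5. Let $\rho(z)$ be the process that performs it, and let
$h(z)$ be the value read. These definitions do not depend on $p$ or $q$, so it
suffices to show that $\norm{a_p-h/s}\le11\,n^{3/4}$. Heights never decrease,
and therefore
\[ h(z)/s\le a_p(z)\le1\qquad\text{for all $z$.} \]

Let $t$ be the time at which $p$ completes line~5. All of the earliest reads
take place before~$t$. Call $z$ \emph{pending} if $\rho(z)$ has not written its
entry $\mathsf{seen}[z]$ by time~$t$. If $z$ is not pending, then $p$ finds this
entry in line~6, and $a_p(z)=h(z)/s$. Moreover, a process writes each reading
before it takes the next one, so $\rho$ is injective on the set of pending
processes.

Let $R$ consist of the first $\lceil n^{3/4}\rceil$ processes that close, or of
all processes that close if there are fewer. By injectivity, at most
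$|R|\le2n^{3/4}$ pending processes $z$ have $\rho(z)\in R$.

Now suppose that $z$ is pending and $\rho(z)\notin R$. Since $\rho(z)$ closes
before it starts line~5, we have $|R|\ge n^{3/4}$, and $h(z)$ was read after the
time $t'$ at which the last member of $R$ closed. By Claim~\ref{cl:expander},
all but at most $8n^{3/4}$ such $z$ satisfy $\Gamma(z)\cap R\ne\emptyset$. For
these $z$, an iteration of line~2 that starts after $t'$ finds a closed process
and writes no height. So the height of $z$ increases at most once after~$t'$. It
was at most $h(z)$ at time $t'$, and hence never exceeds $h(z)+1$. This gives
$a_p(z)\le(h(z)+1)/s$.

In total, at most $10\,n^{3/4}$ coordinates contribute up to $1$ each to
$\norm{a_p-h/s}$, and all others together contribute at most $n/s\le n^{3/4}$.
\end{proof}

Next we show that the vectors $b_p$ are close in every single coordinate.

\begin{claim}\label{cl:marks}
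If $p$ and $q$ complete line~8, then $|b_p(z)-b_q(z)|\le1/r$ for all~$z$.
Moreover, $b_p(z)=1$ for at least one~$z$.
\end{claim}

\begin{proof}
Suppose first that $z$ never sets \textsf{marked}. Then either $a_p(z)<1$, or
the entry $\mathsf{miss}[z]$ of $p$ itself reaches~$r$. No such entry exceeds
$r$, so $b_p(z)=0$ in both cases. Likewise $b_q(z)=0$.

Suppose next that $z$ sets \textsf{marked} at time~$t$. Then $z$ wrote height
$s$, and afterwards found every process not yet closed. Thus its height was $s$
before anybody closed, and every read of it in line~5 returns~$s$. It follows
that $a_p(z)=a_q(z)=1$.

Let $K\le r$ be the largest number of reads of $z$ that a single process
performs in line~7 before time~$t$. No entry $\mathsf{miss}[z]$ ever
exceeds~$K$. Since each miss is written before the next read, some entry
$\mathsf{miss}[z]$ is at least $K-1$ from time $t$ onwards. If all $r$ reads of
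$z$ by $p$ in line~7 take place before $t$, then $K=r$, and $p$ finds this value
in its own register in line~8. Otherwise $p$ starts line~8 after $t$, and finds
a value of at least $K-1$. In either case
$b_p(z)\in\{1-K/r,\,1-(K-1)/r\}$. The same holds for~$q$, which proves the first
assertion.

Finally, let $z$ be the first process to close. It has not seen a closed process
in lines~2 and~3, so it set \textsf{marked} before anybody reached line~7. Hence
$a_p(z)=1$, all entries $\mathsf{miss}[z]$ remain $0$, and $b_p(z)=1$.
\end{proof}

We can now prove (a). If $u,v\in\mathbb R^n$ and $\alpha,\beta>0$ satisfy
$\norm v\le\beta$ and $|\alpha-\beta|\le\norm{u-v}$, then
\begin{equation}\label{eq:normalize}
  \Big\lVert\frac u\alpha-\frac v\beta\Big\rVert_1
  \le\frac{\norm{u-v}}\alpha+\frac{\norm v\,|\alpha-\beta|}{\alpha\beta}
  \le\frac{2\norm{u-v}}\alpha .
\end{equation}

Assume for the moment that both $p$ and $q$ reach line~9, and put
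$\eta:=n^{1/r}-1$. Since $(\ln n)/r\le1$, we have
$\eta\le2(\ln n)/r\le n^{-1/10}/12$. Claim~\ref{cl:marks} gives
\[
  |v_p(z)-v_q(z)|\le\eta\,n^{b_p(z)}=\eta\,(v_p(z)+1)
  \qquad\text{and}\qquad \norm{v_p}\ge n-1\ge n/2 .
\]
Summing over $z$, we get
$\norm{v_p-v_q}\le\eta(\norm{v_p}+n)\le3\eta\norm{v_p}$. So
\eqref{eq:normalize} yields
\begin{equation}\label{eq:second}
  \Big\lVert\frac{v_p}{\norm{v_p}}-\frac{v_q}{\norm{v_q}}\Big\rVert_1
  \le6\eta\le\frac{n^{-1/10}}2 .
\end{equation}

In general, regardless of the line in which $p$ returns, we can write
\[
  \pi_p=\frac{a_p}{\max\{\theta,\norm{a_p}\}}+\mu_p\frac{v_p}{\norm{v_p}},
  \qquad \mu_p:=\max\Big\{0,1-\frac{\norm{a_p}}\theta\Big\},
\]
where the second summand is read as zero if $\mu_p=0$. Let
$\delta:=\norm{a_p-a_q}$. By~\eqref{eq:normalize}, the first summands of $\pi_p$
and $\pi_q$ differ by at most $2\delta/\theta$. We also have
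$|\mu_p-\mu_q|\le\delta/\theta$. If $\mu_p=0$ or $\mu_q=0$, then the second
summands differ by exactly $|\mu_p-\mu_q|$. Otherwise both processes reach
line~9, and by~\eqref{eq:second} the second summands differ by at most
$|\mu_p-\mu_q|+n^{-1/10}/2$. With Claim~\ref{cl:heights}, we conclude that
\[
  \norm{\pi_p-\pi_q}\le\frac{3\delta}\theta+\frac{n^{-1/10}}2
  \le\frac{66\,n^{3/4}}{132\,n^{17/20}}+\frac{n^{-1/10}}2=n^{-1/10}.
\]

It remains to prove (b). If $\pi_q(z)>0$, then $a_q(z)>0$, because $v_q(z)$ can
be positive only if $a_q(z)=1$. We show that $z$ writes its input before $p$
starts line~6, so that $p$ reads it there. This is clear if $p$ reads a positive
height of $z$ in line~5. Otherwise $p$ writes $\mathsf{seen}[z]=0$. Since
$a_q(z)>0$, process $q$ does not find this entry, and so $q$ starts line~6
before $p$ does. By then, $q$ has itself read a positive height of $z$ in
line~5, again because $a_q(z)>0$. So $z$ has already written its input.
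\end{proof}

\section{Consequences for step complexity}

It remains to derive the three theorems from Lemmas~\ref{lem:lower}
and~\ref{lem:upper}.

\thmUpper*

\begin{proof}
The processes run a sequence of instances of the procedure from
Lemma~\ref{lem:upper}, each instance on its own registers. Let $u_p^0$ be the
input of~$p$. In instance $i\ge1$, process $p$ submits $u_p^{i-1}$, obtains a
probability vector $\pi_p^i$, and computes
\[
  u_p^i:=\sum_{z\colon\pi_p^i(z)>0}\pi_p^i(z)\,u_z^{i-1}.
\]
By (b), it knows all values in this sum. Let $S_p\le S$ be the diameter of the
set of inputs that $p$ reads in the first instance, and let $k_p$ be the
smallest integer $k\ge1$ with $S_p\,n^{-(k-1)/10}\le\eps$. Process $p$ stops
after instance $k_p$ and decides on~$u_p^{k_p}$. Since
$k_p\le2+10\log^+(S/\eps)/\log n$, the number of steps is as claimed.

To prove correctness, fix a finite execution. Let $U_0$ be the set of inputs of
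the participants, and for $i\ge1$ let $U_i$ be the set of values $u_p^i$
computed in this execution. We have $U_i\subseteq\conv U_{i-1}$ for all
$i\ge1$, which implies validity. If $p$ and $q$ complete instance $i$, and
$u\in U_{i-1}$ is arbitrary, then
\[
  u_p^i-u_q^i=\sum_z\big(\pi_p^i(z)-\pi_q^i(z)\big)\big(u_z^{i-1}-u\big),
\]
where $z$ ranges over the processes that have submitted a value to instance~$i$.
By (a), it follows that $\diam U_i\le n^{-1/10}\diam U_{i-1}$.

Suppose that $p$ and $q$ decide, and that $k_p\le k_q$. By (b), every element of
$U_1$ is a convex combination of inputs that $p$ has read, so
$\diam U_1\le S_p$. Both decisions lie in $\conv U_{k_p}$. Taking the convex
hull does not increase the diameter, so their distance is at most
$S_p\,n^{-(k_p-1)/10}\le\eps$.
\end{proof}

\thmWriters*

\begin{proof}
Let $T$ be the step complexity. Put $\lambda:=\log(1/\eps)/\log n$ and
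$m:=\lfloor n/(6d)\rfloor\ge n/(12d)$.

Let a process $x$ have input $0$, and let all others have input~$1$. For every
$z\ne x$, the solo execution of $x$ from the initial configuration must read a
register that $z$ may write. Otherwise we could let $z$ run alone and
decide~$1$, after which $x$ would run alone and still decide~$0$. Hence
$T\ge(n-1)/d\ge2m$.

Now let $k:=\lfloor\lambda/4\rfloor-1$. If $k\ge0$, then
$n^{-4k}\ge n^4\eps>2\eps$, and Lemma~\ref{lem:lower} gives $T\ge km/2$. For
$k<0$ this inequality is trivial. Since $k\ge\lambda/4-2$, we get
$T\ge m\lambda/8-m$. Adding the two bounds yields $2T\ge m(1+\lambda/8)$, and
thus
\[
  T\ge\frac{m(1+\lambda)}{16}\ge\frac{n(1+\lambda)}{192\,d}.\qedhere
\]
\end{proof}

\thmLower*

\begin{proof}
For $n\ge6$, this is Theorem~\ref{thm:writers} with $d=1$. For $2\le n\le5$, the
assertion is that the step complexity is $\Omega(1+\log(1/\eps))$. This follows
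from the bound $n-1$ given in the introduction, together with Herlihy's
theorem~\cite{Herlihy} that two processes with inputs $0$ and $1$ can be forced
to take $\Omega(\log(1/\eps))$ steps.
\end{proof}

\section{Conclusions}

We have shown that deterministic wait-free approximate agreement on $[0,1]$ with
single-writer registers has step complexity $\Theta(n+n\log(1/\eps)/\log n)$.
Any precision that is polynomial in $1/n$ costs only a constant factor more than
reading every register once. Beyond that, each further bit of precision costs
$\Theta(n/\log n)$ steps, independently of the dimension.

Two questions about related models remain. First, in each instance of our
procedure, a register holds $\mathcal O(n\log n)$ bits in addition to the
submitted value. We do not know whether the same step complexity is possible
with only $\mathcal O(\log n)$ additional bits per register. Second,
Theorem~\ref{thm:writers} is tight for every constant $d$, but we have no
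matching algorithm when the number of writers grows with~$n$.

\begin{thebibliography}{99}

\bibitem{AER}
D.~Alistarh, F.~Ellen, and J.~Rybicki.
Wait-free approximate agreement on graphs.
\emph{Theoretical Computer Science}, 948:113733, 2023.

\bibitem{AspnesNotes}
J.~Aspnes.
Notes on theory of distributed systems. arXiv:2001.04235.

\bibitem{AE}
H.~Attiya and F.~Ellen.
The step complexity of multidimensional approximate agreement.
In \emph{Proc.\ OPODIS 2022}, LIPIcs 253, pages 6:1--6:12, 2023.

\bibitem{ALS}
H.~Attiya, N.~Lynch, and N.~Shavit.
Are wait-free algorithms fast?
\emph{Journal of the ACM}, 41(4):725--763, 1994.

\bibitem{BMZ}
O.~Biran, S.~Moran, and S.~Zaks.
Tight bounds on the round complexity of distributed 1-solvable tasks.
\emph{Theoretical Computer Science}, 145:271--290, 1995.

\bibitem{CKS}
B.~S. Chlebus, D.~R. Kowalski, and A.~A. Shvartsman.
Collective asynchronous reading with polylogarithmic worst-case overhead.
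In \emph{Proc.\ STOC}, 2004.

\bibitem{DLPSW}
D.~Dolev, N.~A. Lynch, S.~S. Pinter, E.~W. Stark, and W.~E. Weihl.
Reaching approximate agreement in the presence of faults.
\emph{Journal of the ACM}, 33(3):499--516, 1986.

\bibitem{Fekete}
A.~D. Fekete.
Asymptotically optimal algorithms for approximate agreement.
\emph{Distributed Computing}, 4:9--29, 1990.

\bibitem{FLP}
M.~J. Fischer, N.~A. Lynch, and M.~S. Paterson.
Impossibility of distributed consensus with one faulty process.
\emph{Journal of the ACM}, 32(2):374--382, 1985.

\bibitem{FPR}
P.~Fraigniaud, A.~Paz, and S.~Rajsbaum.
A speedup theorem for asynchronous computation with applications to consensus
and approximate agreement.
In \emph{Proc.\ PODC}, 2022. arXiv:2206.05356.

\bibitem{Herlihy}
M.~Herlihy.
Impossibility results for asynchronous PRAM.
In \emph{Proc.\ SPAA}, 1991.

\bibitem{HS}
G.~Hoest and N.~Shavit.
Toward a topological characterization of asynchronous complexity.
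\emph{SIAM Journal on Computing}, 36(2):457--497, 2006.

\bibitem{Lamport}
L.~Lamport.
A fast mutual exclusion algorithm.
\emph{ACM Transactions on Computer Systems}, 5(1):1--11, 1987.

\bibitem{LA}
M.~C. Loui and H.~H. Abu-Amara.
Memory requirements for agreement among unreliable asynchronous processes.
\emph{Advances in Computing Research}, 4:163--183, 1987.

\bibitem{Moran}
S.~Moran.
Using approximate agreement to obtain complete disagreement: the output
structure of input-free asynchronous computations.
In \emph{Proc.\ ISTCS}, 1995.

\bibitem{Schenk}
E.~Schenk.
Faster approximate agreement with multi-writer registers.
In \emph{Proc.\ FOCS}, 1995.

\end{thebibliography}

\end{document}
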